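\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{The quenched invariance principle under the conditions of Dedecker--Rio and Kipnis--Varadhan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a stationary square integrable sequence satisfies the quenched functional central limit theorem whenever $X_0\E(S_n|\F_0)$ is bounded in $\LL^1$. Its partial sums are then almost surely within $o(\sqrt n)$ of a martingale. Boundedness cannot be replaced by any rate of growth. For a function of a reversible Markov chain, we show that a finite asymptotic variance is enough, which answers a question of Kipnis and Varadhan. As an application, the random walk among ergodic conductances satisfies the quenched invariance principle under first moment conditions, in every dimension. The reversible case rests on a maximal inequality for stopped chains.
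\end{abstract}

\section{Introduction}

Consider a Markov chain $(\xi_i)$ with kernel $P$ and invariant probability $\pi$, a function $f\in\LL^2(\pi)$, and the sums $S_n=f(\xi_1)+\dots+f(\xi_n)$. The central limit theorem (CLT) for $n^{-1/2}S_n$, or its functional form (FCLT), is called annealed when $\xi_0$ has law $\pi$. It is called quenched when it holds from $\pi$-almost every starting point. Without irreducibility the second property is strictly stronger: Derriennic and Lin (2001) give an example with a normal operator $P$.

Cuny and Merlev\`ede (2014) obtained the quenched FCLT under the $\LL^2$ criterion of Maxwell and Woodroofe (2000). Our starting point is the theorem of Dedecker, Merlev\`ede and Peligrad (2014), referred to below as DMP, who obtained it under the $\LL^1$ criterion
\begin{equation}\label{DMP}
\sum_{k\ge0}\pi(|fP^kf|)<\infty .
\end{equation}
Barrera, Peligrad and Peligrad (2016) gave further criteria, involving the maximal function $\sup_n|f+\dots+P^nf|$. They also stated two conjectures, each of which weakens \eqref{DMP}.

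The first is that the quenched FCLT holds when $\sum_k fP^kf$ converges in $\LL^1(\pi)$. This is the condition of the annealed theorem of Dedecker and Rio (2000). The second is that, for a reversible chain, the absolute values in \eqref{DMP} can be dropped altogether. This is the question raised by Kipnis and Varadhan (1986, Remark 1.7) about their annealed theorem. Partial answers are due to Derriennic and Lin (2001) and to Cuny and Peligrad (2012). The latter prove the quenched CLT when the spectral measure of $f$ integrates $(\log^+|\log(1-t)|)^2/(1-t)$, whereas a finite variance only means that it integrates $1/(1-t)$.

We prove both conjectures, in a stronger form. By Theorem \ref{thmA}, the partial sums of $\sum_k fP^kf$ need only be bounded in $\LL^1$. This also weakens the hypothesis of the annealed theorem, and it yields the law of the iterated logarithm. By Theorem \ref{thmB}, for an ergodic reversible chain the quenched FCLT is equivalent to a finite asymptotic variance, and even to the tightness of $n^{-1/2}S_n$. Section \ref{RCM} treats random walks among random conductances.

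Both proofs decompose the error of a martingale approximation according to its size. For Theorem \ref{thmA} we construct a martingale-coboundary decomposition whose transfer function is merely measurable. Theorem \ref{thmB} follows from a weak type inequality, which in turn follows from the inequality for stopped chains proved in Section \ref{stopped}.

\section{Results}\label{results}

We work in the setting of DMP. The map $T$ is an invertible, bimeasurable, measure preserving transformation of $(\Omega,\mathcal A,\PP)$, with invariant $\sigma$-algebra $\I$. We fix $\F_0\subseteq T^{-1}\F_0$, and we set $\F_k=T^{-k}\F_0$ and $\E_k=\E(\cdot|\F_k)$. A regular conditional probability given $\F_0$ is assumed to exist, and $\E_0$ is computed from it. Given a variable $Y_0$, we write $Y_k=Y_0\circ T^k$.

Let $X_0\in\LL^2$ be $\F_0$-measurable. Put $S_0=0$, $S_n=X_1+\dots+X_n$, and let $W_n\in C([0,1])$ be the polygonal line with $W_n(k/n)=n^{-1/2}S_k$. The class $\mathcal H^*$ consists of the continuous $\varphi:C([0,1])\to\mathbb R$ with $\sup_x|\varphi(x)|/(1+\|x\|_\infty^2)<\infty$, and $W$ denotes the Wiener measure.

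\begin{defn}
The quenched FCLT holds with variance $\eta$ if, outside one null set, for every $\varphi\in\mathcal H^*$,
\begin{equation}\label{QF}
\lim_{n\to\infty}\E_0(\varphi(W_n))=\int\varphi(z\sqrt\eta)\,W(dz),
\end{equation}
and if for each $\varphi$ this convergence also takes place in $\LL^1$.

Property {\rm(MA)} holds if there is an $\F_0$-measurable $D_0\in\LL^2$ with $\E_0(D_1)=0$ such that $M_n=D_1+\dots+D_n$ satisfies
\begin{equation}\label{MA}
\lim_{n\to\infty}\frac1n\E_0\Big(\max_{k\le n}(S_k-M_k)^2\Big)=0\quad\text{almost surely and in }\LL^1 .
\end{equation}
\end{defn}

Property (MA) is called $\LL^2_0$-MMA by Dedecker and Merlev\`ede (2025). It implies the quenched FCLT with $\eta=\E(D_0^2|\I)=\lim n^{-1}\E_0(S_n^2)$; see Lemma \ref{transfer}. Theorem 2.1 of DMP states that the quenched FCLT holds when $\sum_k\|X_0\E_0(X_k)\|_1<\infty$. Here is our first result.

\begin{thm}\label{thmA}
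Assume that $\sup_n\|X_0\E_0(S_n)\|_1<\infty$, or only that
\begin{equation}\label{cond}
\liminf_{n\to\infty}\E\Big[\Big(\frac1n\sum_{k=0}^{n-1}X_0\E_0(S_k)\Big)^+\Big]<\infty .
\end{equation}
Then {\rm(MA)} and the quenched FCLT hold. Moreover
\begin{equation}\label{as}
S_n-M_n=o(\sqrt n)\quad\text{almost surely.}
\end{equation}
\end{thm}

Proposition \ref{sharp} shows that no unbounded growth of $\|X_0\E_0(S_n)\|_1$ can be allowed.

Now let $(\xi_i)_{i\in\mathbb Z}$ be the canonical stationary Markov chain on a Polish space $\mathcal S$, with kernel $P$ and marginal $\pi$, and let $\F_0=\sigma(\xi_i,i\le0)$. Then $\E_0$ acts on functions of the future as $\E^{\xi_0}$, where $\PP^x$ is the law of the chain started at $x$. The chain is reversible if $Q(dx,dy)=\pi(dx)P(x,dy)$ is symmetric. In that case, $\HH$ denotes the Hilbert space of those $\theta\in\LL^2(Q)$ which satisfy $\theta(y,x)=-\theta(x,y)$.

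\begin{thm}\label{thmB}
Assume that the chain is reversible.
\begin{enumerate}
\item If $X_k=\theta(\xi_{k-1},\xi_k)$ with $\theta\in\HH$, then {\rm(MA)} and the quenched FCLT hold.
\item If $X_k=f(\xi_k)$ with $f\in\LL^2(\pi)$, then {\rm(MA)} and the quenched FCLT are each equivalent to
\begin{equation}\label{KV}
\liminf_{n\to\infty}n^{-1}\E(S_n^2)<\infty .
\end{equation}
If the chain is ergodic, they are also equivalent to the tightness of $(n^{-1/2}S_n)$ under $\PP$.
\end{enumerate}
\end{thm}

Ergodicity is meant in the sense of ergodic theory, and no irreducibility is required. Condition \eqref{KV} holds whenever $\sum_k\pi(fP^kf)$ converges. Item 1 is the quenched form of the theorem of De Masi \emph{et al.} (1989), in discrete time. For irreducible aperiodic reversible chains, the fact that tightness implies \eqref{KV} is due to Brown, Rosenthal and Zhou (2026), and our proof of that implication adapts theirs.

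\begin{rmk}\rm
The variable $X_0$ is the sum of $\E_0(X_1)$, of the martingale difference $X_0-\E_{-1}(X_0)$, and of an $\LL^2$ coboundary. Coboundaries in $\LL^2$ are covered by Proposition \ref{cob}. So Theorem \ref{thmA} remains true if \eqref{cond} is assumed for the sequence generated by $\E_0(X_m)$, for some $m\ge0$. With $m=1$ this contains Theorem 3 of Barrera \emph{et al.} (2016). We do not claim that \eqref{cond} is necessary, or that it contains the Maxwell--Woodroofe criterion.
\end{rmk}

\section{Applications}

\subsection{Moment conditions and the law of the iterated logarithm}

\begin{cor}
Let $2\le p\le\infty$ and $1/p+1/q=1$. If $X_0\in\LL^p$ and $\sup_n\|\E_0(S_n)\|_q<\infty$, then the conclusions of Theorem \ref{thmA} hold.
\end{cor}

This is H\"older's inequality. Barrera \emph{et al.} (2016) require $\sup_n|\E_0(S_n)|\in\LL^q$. Coboundaries under moment conditions of this kind were studied by Voln\'y and Samek (2000) and by Giraudo (2015).

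\begin{cor}
If $T$ is ergodic and \eqref{cond} holds, then almost surely
$$\limsup_{n\to\infty}\frac{S_n}{\sqrt{2n\log\log n}}=\sqrt\eta .$$
\end{cor}

Indeed, Stout (1970) proved this for martingales with stationary ergodic increments in $\LL^2$, and \eqref{as} transfers it to $S_n$. For strongly mixing sequences the result goes back to Rio (1995). To our knowledge it was not known under the condition of DMP.

\subsection{Random walks among random conductances}\label{RCM}

Let $c=(c_{x,y})_{x,y\in\mathbb Z^d}$ be random numbers with $c_{x,y}=c_{y,x}\ge0$ and $c_{x,x}=0$. Their law $\mathbf P$ is invariant and ergodic under translations, and the graph on $\mathbb Z^d$ with edges $\{c_{x,y}>0\}$ is almost surely connected. Given $c$, the walk $(Z_n)$ starts at $0$ and jumps from $x$ to $y$ with probability $c_{x,y}/\sum_zc_{x,z}$.

\begin{cor}\label{corRCM}
Assume that $\mathbf E\sum_z|z|^2c_{0,z}<\infty$. For $\mathbf P$-almost every $c$, the polygonal line through the points $(k/n,n^{-1/2}Z_k)$ converges in law to a Brownian motion with a deterministic covariance matrix $\Sigma$. If $\mathbf E(1/c_{0,e})<\infty$ for each coordinate vector $e$, then $\Sigma$ is invertible.
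\end{cor}

For nearest neighbour walks the hypotheses reduce to $c_{0,e},\,1/c_{0,e}\in\LL^1$. This case was known for $d\le2$; see Biskup (2011). For $d\ge3$, the best moment condition that we know of is $c_{0,e}\in\LL^p$ and $1/c_{0,e}\in\LL^q$ with $1/p+1/q<2/(d-1)$. It is due to Bella and Sch\"affner (2020), who improved on Andres, Deuschel and Slowik (2015). For long jumps, see Biskup \emph{et al.} (2021). Barlow, Burdzy and Tim\'ar (2016) show, for the variable speed walk, that moments of order less than one are not enough.

\medskip\noindent\textbf{Proof.}
Attach to the sites independent uniform labels, independent of $c$. The labelled environment $\omega$ is still ergodic, and its translates $\omega^z$, $z\in\mathbb Z^d$, are almost surely distinct. The chain $\xi_n=\omega^{Z_n}$ is reversible for the probability $\pi$ proportional to $(\sum_zc_{0,z})\mathbf P$. It is ergodic because, by connectivity, its invariant sets are translation invariant.

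Set $\theta(\omega,\omega^z)=z$. The coordinates of $\theta$ belong to $\HH$, and $Z_n=\sum_{k\le n}\theta(\xi_{k-1},\xi_k)$. By Theorem \ref{thmB}, $Z_n$ is approximated as in \eqref{MA} by an $\mathbb R^d$-valued martingale with stationary ergodic increments in $\LL^2$. By Birkhoff's theorem, for almost every $\omega$ its normalized conditional covariances converge and Lindeberg's condition holds, $\PP^\omega$-almost surely. The martingale FCLT gives the convergence. The labels do not affect the law of the walk, so they may be discarded.

The proof of Theorem \ref{thmB} shows that $(y\cdot\Sigma y)^{1/2}$ is the distance in $\HH$ from $y\cdot\theta$ to the closure $\HH_0$ of the functions $\phi(\omega')-\phi(\omega)$, with $\phi$ bounded. If $\mathbf E(1/c_{0,e})<\infty$, the linear form $v\mapsto\mathbf E\,v(\omega,\omega^e)$ is continuous on $\HH$ by the Cauchy--Schwarz inequality. It vanishes on $\HH_0$ by stationarity, and its value at $y\cdot\theta$ is $y\cdot e$. Hence $y\cdot\Sigma y=0$ forces $y=0$. $\square$

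\section{Some general results}

We use the following form of the Dunford--Schwartz theorem (DMP, Lemma 7.1). If $Y_1$ is integrable and $\F_1$-measurable, then
\begin{equation}\label{erg}
\frac1n\sum_{k=1}^n\E_0(Y_k)\to\E(Y_1|\I)\quad\text{almost surely and in }\LL^1 .
\end{equation}

\subsection{From the approximation to the quenched FCLT}

\begin{lma}\label{transfer}
Property {\rm(MA)} implies the quenched FCLT with $\eta=\E(D_0^2|\I)$.
\end{lma}

\noindent\textbf{Proof.}
Let $W_n'$ be the polygonal line built from $M_n$. It satisfies the quenched FCLT with this $\eta$, by the theorem of DMP applied to $D_0$. By \eqref{MA}, $\E_0\|W_n-W_n'\|_\infty^2\to0$ almost surely and in $\LL^1$.

Convergence of integrals for all $\varphi\in\mathcal H^*$ amounts to weak convergence together with convergence of the second moment of $\|\cdot\|_\infty$. Both pass from $W_n'$ to $W_n$ under almost every conditional probability, which gives \eqref{QF}. Finally, $|\E_0\varphi(W_n)|$ is at most a constant times $1+\E_0\|W_n'\|_\infty^2+\E_0\|W_n-W_n'\|_\infty^2$. This sequence converges in $\LL^1$, so $\E_0\varphi(W_n)$ is uniformly integrable. $\square$

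\subsection{Coboundaries with a measurable transfer function}

\begin{prop}\label{cob}
Let $D_0\in\LL^2$ and $g_0$ be $\F_0$-measurable real random variables such that
\begin{equation}\label{dec}
X_1=D_1+g_0-g_1,\qquad \E_0(D_1)=0,\qquad X_0g_0\in\LL^1 .
\end{equation}
Then \eqref{MA} and \eqref{as} hold.
\end{prop}

No integrability is asked of $g_0$ itself. We have $S_n-M_n=g_0-g_n$, and both proofs use Taylor's formula on each side of the identity
\begin{equation}\label{two}
g_k+X_k=g_{k-1}+D_k .
\end{equation}

\noindent\textit{Proof of \eqref{MA}.}
Fix $L>0$. Let $m(u)$ be the distance from $u$ to $\{g_0\}\cup[-L,L]$, and define the $\F_0$-measurable random function
$$\psi(x)=\int_{g_0}^x\sgn(u-g_0)\,m(u)\,du .$$
Its derivative is $1$-Lipschitz, and $|\psi'(x)|=m(x)\le\min(|x-g_0|,\,|x|\one_{|x|>L})$. Moreover,
\begin{equation}\label{psi}
\tfrac12\psi'(x)^2\le\psi(x)\le\tfrac12(x-g_0)^2,\qquad \psi(x)\ge\tfrac16(|x-g_0|-2L)_+^2 .
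\end{equation}
The first inequality follows from $m(u)\ge m(x)-|x-u|$. For the last one, note that the points between $g_0$ and $x$ where $m\le s$ have Lebesgue measure at most $2L+3s$, and integrate over $s>0$.

Since $|\psi(x+y)-\psi(x)-\psi'(x)y|\le y^2\one_{|x|+|y|>L}$, the identity \eqref{two} gives
$$\psi(g_k)-\psi(g_{k-1})\le\psi'(g_{k-1})D_k+h_k ,$$
where
$$h_k=|X_kg_k|\one_{|g_k|>L}+X_k^2\one_{|g_k|+|X_k|>L}+D_k^2\one_{|g_{k-1}|+|D_k|>L}.$$
Put $Y=\max_{k\le n}\psi(g_k)$, $H=h_1+\dots+h_n$ and $N_k=\sum_{j=1}^k\psi'(g_{j-1})D_j$. As $g_k-g_0\in\LL^2$, the variable $Y$ is integrable and $(N_k)$ is a martingale. We have $Y\le\max_{k\le n}|N_k|+H$. By \eqref{psi}, the quadratic variation of $N$ up to time $n$ is at most $2YH$.

Davis's inequality (1970) bounds the expected maximum of a martingale by a universal constant $c$ times the expected square root of its quadratic variation. Applied conditionally on $\F_0$, it yields
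$$\E_0(Y)\le c\sqrt{2\,\E_0(Y)\E_0(H)}+\E_0(H)\le\tfrac12\E_0(Y)+(1+c^2)\E_0(H).$$
By \eqref{psi}, $\max_{k\le n}(g_k-g_0)^2\le8L^2+12Y$. Therefore
$$\frac1n\E_0\Big(\max_{k\le n}(g_k-g_0)^2\Big)\le\frac{8L^2}n+\frac{24(1+c^2)}n\sum_{k=1}^n\E_0(h_k).$$
The variable $h_1$ is integrable and decreases to $0$ as $L\to\infty$. We conclude by using \eqref{erg} and then letting $L\to\infty$. $\square$

\medskip\noindent\textit{Proof of \eqref{as}.}
Let $\chi$ be a $C^2$ function equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$. For $m\ge0$, put $\chi_m(x)=\chi(2^{-m}x)$. Each $x$ satisfies $2^m<|x|<2^{m+1}$ for at most one $m$. Hence, for a constant $C$,
$$\sum_m4^m\big(\chi_m'(x)^2+|\chi_m''(x)|\big)\le C,\qquad\sum_m4^m|\chi_m'(x)|\le C|x| .$$
By \eqref{two} and Taylor's formula with integral remainder,
$$\chi_m(g_k)-\chi_m(g_{k-1})=\chi_m'(g_{k-1})D_k+\Delta_{m,k},\qquad
\sum_m4^m|\Delta_{m,k}|\le C\big(|X_kg_k|+X_k^2+D_k^2\big).$$
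Fix a positive integer $K$. Doob's inequality and stationarity give
$$\sum_m\E\Big[\max_{k\le K4^m}\Big(\sum_{j=1}^k\chi_m'(g_{j-1})D_j\Big)^2+\sum_{k=1}^{K4^m}|\Delta_{m,k}|\Big]
\le CK\,\E\big(|X_0g_0|+X_0^2+5D_0^2\big)<\infty .$$
Consequently $\max_{k\le K4^m}|\chi_m(g_k)-\chi_m(g_0)|\to0$ almost surely. Since $\chi_m(g_0)=0$ for large $m$, we have $\max_{k\le K4^m}|g_k|<2^{m+1}$ for large $m$. Thus $\limsup|g_n|/\sqrt n\le4/\sqrt K$ almost surely, and $K$ is arbitrary. $\square$

\subsection{A weak type inequality for reversible chains}\label{weak}

In this subsection the chain is reversible, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\LL^2(Q)$. For $\phi\in\LL^2(\pi)$ and $\theta\in\HH$, put
$$\nabla\phi(x,y)=\phi(y)-\phi(x),\qquad b_\theta(x)=\int\theta(x,y)P(x,dy),\qquad A_k(\theta)=\sum_{s=0}^{k-1}\theta(\xi_s,\xi_{s+1}).$$
The symmetry of $Q$ gives, for $\phi,\phi'\in\LL^2(\pi)$,
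\begin{equation}\label{ibp}
\langle\nabla\phi,\theta\rangle=-2\pi(\phi\,b_\theta),\qquad\langle\nabla\phi,\nabla\phi'\rangle=2\pi(\phi\,(I-P)\phi').
\end{equation}
Let $\HH_0$ be the closure in $\HH$ of $\{\nabla\phi:\phi\text{ bounded}\}$. It contains $\nabla\phi$ for every $\phi\in\LL^2(\pi)$.

The main estimate is the following one, whose proof is deferred to Section \ref{stopped}. We write $\Lambda(Y)$ for the integral of $Y$ with respect to a measure $\Lambda$.

\begin{thm}\label{thmstop}
Let $\Lambda$ be a finite measure on a space with a filtration $(\mathcal G_s)_{s\ge0}$, under which $(\xi_s)_{s\ge0}$ is a $(\mathcal G_s)$-Markov chain with the reversible kernel $P$. Let $\zeta$ be a bounded stopping time. Assume that, for some $\kappa>0$,
\begin{equation}\label{occ}
\Lambda\Big(\sum_{0\le s<\zeta}\phi(\xi_s)\Big)\le\kappa\,\pi(\phi)\quad\text{for every measurable }\phi\ge0 .
\end{equation}
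Then $\Lambda\big(\max_{k\le\zeta}A_k(\theta)^2\big)\le400\,\kappa\,\|\theta\|^2$ for every $\theta\in\HH$.
\end{thm}

\begin{prop}\label{propweak}
For $\theta\in\HH$, let $u_n^\theta(x)=\E^x(\max_{k\le n}A_k(\theta)^2)$. For every $K>0$,
\begin{equation}\label{wt}
\pi\Big(\sup_{n\ge1}\frac{u_n^\theta}n>K\Big)\le\frac{9000\,\|\theta\|^2}K .
\end{equation}
If $\theta\in\HH_0$, then $u_n^\theta/n\to0$ $\pi$-almost everywhere and in $\LL^1(\pi)$.
\end{prop}

\noindent\textbf{Proof.}
We use a selection in the manner of Vitali's covering lemma, with resolvents in place of balls. Fix $N$. For $0\le j\le N$, put $\lambda_j=2^{-j}$ and $E_j=\{u^\theta_{2^j}>K2^j\}$. Define successively, for $j=N,N-1,\dots,0$,
$$B_j=\Big(E_j\setminus\bigcup_{i>j}B_i\Big)\cap\Big\{\sum_{i>j}r_i\le1\Big\},\qquad
r_j=\lambda_j\sum_{s\ge0}(1+\lambda_j)^{-s-1}P^s\one_{B_j}.$$
The sets $B_j$ are disjoint, and
$$\pi(r_j)=\pi(B_j),\qquad(I-P)r_j=\lambda_j(\one_{B_j}-r_j),\qquad\lambda_j\sum_{s<2^j}P^s\one_{B_j}\le e\,r_j .$$
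Let $r=\sum_jr_j$. The union of the $E_j$ is contained in $\{r>1\}\cup\bigcup_jB_j$. Hence
\begin{equation}\label{vit}
\pi\Big(\bigcup_jE_j\Big)\le2\sum_j\pi(B_j).
\end{equation}

We claim that $r\le2$ almost everywhere. Suppose that $r(x)>2$. If $x$ lies in no $B_j$, then clearly $(I-P)r(x)<0$. If $x\in B_j$, then $\sum_{i\le j}r_i(x)>1$. As $\lambda_i\ge\lambda_j$ for $i\le j$, we again get
$$(I-P)r(x)=\lambda_j-\sum_i\lambda_ir_i(x)<0 .$$
On the other hand, $2\pi\big((r-2)_+(I-P)r\big)=\langle\nabla(r-2)_+,\nabla r\rangle\ge0$. So $\pi(r>2)=0$, as claimed.

On $\{0,\dots,N\}\times\mathcal S^{\mathbb N}$, consider the measure
$$\Lambda=\sum_j\lambda_j\,\delta_j\otimes\int_{B_j}\PP^x\,\pi(dx).$$
The index $j$ is known at time $0$, and we take $\zeta=2^j$. By reversibility, the left side of \eqref{occ} equals $\sum_j\lambda_j\sum_{s<2^j}\pi(\phi\,P^s\one_{B_j})$, which is at most $e\,\pi(\phi r)\le2e\,\pi(\phi)$. Theorem \ref{thmstop} now gives
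$$K\sum_j\pi(B_j)\le\sum_j\lambda_j\,\pi\big(\one_{B_j}u^\theta_{2^j}\big)\le800e\,\|\theta\|^2 .$$
Combine this with \eqref{vit} and let $N\to\infty$. Since $\sup_nu_n^\theta/n\le2\sup_j2^{-j}u^\theta_{2^j}$ and $3200e<9000$, we obtain \eqref{wt}.

For bounded $\phi$, we have $u_n^\theta\le2u_n^{\theta-\nabla\phi}+8\|\phi\|_\infty^2$. Thus, by \eqref{wt},
$$\pi\big(\limsup u_n^\theta/n>K\big)\le18000\,\|\theta-\nabla\phi\|^2/K .$$
Theorem \ref{thmstop} with $\Lambda=\PP$ and $\zeta=\kappa=n$ also gives $\limsup\pi(u_n^\theta)/n\le800\,\|\theta-\nabla\phi\|^2$. When $\theta\in\HH_0$, both bounds can be made arbitrarily small. $\square$

\section{Proofs of the main theorems and additional comments}

\subsection{Proof of Theorem \ref{thmA}}

By Proposition \ref{cob} and Lemma \ref{transfer}, it is enough to derive \eqref{dec} from \eqref{cond}. We start from the averaged decomposition of Wu and Woodroofe (2004). Set
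$$g_0^{(n)}=\frac1n\sum_{k=0}^{n-1}\E_0(S_k),\qquad D_1^{(n)}=\frac1n\sum_{k=1}^n(\E_1-\E_0)(S_k),\qquad e^{(n)}=\frac1n\E_0(S_n).$$
Since $X_1+g_1^{(n)}=n^{-1}\sum_{k=1}^n\E_1(S_k)$, we have
\begin{equation}\label{decn}
X_1=D_1^{(n)}+g_0^{(n)}-g_1^{(n)}+e^{(n)} .
\end{equation}
Orthogonality and stationarity give $\E(S_n^2)=\|\E_0(S_n)\|_2^2+\sum_{k=1}^n\|(\E_1-\E_0)(S_k)\|_2^2$. Hence, by convexity,
\begin{equation}\label{var}
\|D_1^{(n)}\|_2^2+n\|e^{(n)}\|_2^2\le\frac1n\E(S_n^2)=\E(X_0^2)+2\E\big(X_0g_0^{(n)}\big).
\end{equation}
By \eqref{cond}, $\E(X_0g_0^{(n)})^+$ is bounded along a subsequence. Along it, \eqref{var} shows that $\E(X_0g_0^{(n)})^-$ and $\|D_1^{(n)}\|_2$ are bounded, and that $e^{(n)}\to0$ in $\LL^2$.

By the theorem of Koml\'os (1967), an $\LL^1$-bounded sequence has a subsequence all of whose subsequences converge almost surely, in the sense of Ces\`aro, to an integrable variable. We may thus choose $(n_i)$ so that $e^{(n_i)}\to0$ almost surely, and so that the Ces\`aro means of $D_1^{(n_i)}$ and of $X_0g_0^{(n_i)}$ converge almost surely to integrable limits. Call the first limit $D_1$. The means being bounded in $\LL^2$, we have $D_1\in\LL^2$ and $\E_0(D_1)=0$.

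Let $\Gamma$ be the set on which the Ces\`aro means of $g_0^{(n_i)}$ have a finite limit. Up to null sets, $\Gamma$ contains $\{X_0\ne0\}$, and it is invariant by \eqref{decn}. It therefore contains the complement of
$$\Omega_0=\{X_k=0\text{ for all }k\le0\}\in\F_0 .$$
Now $T^{-1}\Omega_0\subseteq\Omega_0$, so $\Omega_0$ is invariant up to a null set, and all the $X_k$ vanish almost surely on it. Hence $g_0^{(n)}=0$ almost surely on $\Omega_0$, and $\PP(\Gamma)=1$.

Let $g_0$ be the limit. Then $X_0g_0\in\LL^1$, and passing to the limit in \eqref{decn} gives \eqref{dec}. $\square$

\subsection{Proof of Theorem \ref{thmB}}

\noindent\textit{Item 1.}
Write $\theta=\theta^0+\theta^\perp$, with $\theta^0\in\HH_0$ and $\theta^\perp$ orthogonal to $\HH_0$. By \eqref{ibp}, $b_{\theta^\perp}=0$, so $D_k=\theta^\perp(\xi_{k-1},\xi_k)$ is a martingale difference. As $S_n-M_n=A_n(\theta^0)$, Proposition \ref{propweak} gives (MA).

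\medskip\noindent\textit{Item 2.}
Property (MA) implies the quenched FCLT. The latter implies \eqref{KV}, by taking $\varphi(x)=x(1)^2$, and it also implies tightness. For the converses, consider the condition that, for some $C$,
\begin{equation}\label{Hm}
|\pi(f\phi)|\le C\|\nabla\phi\|\quad\text{for every bounded }\phi .
\end{equation}

We first show that \eqref{Hm} implies (MA). By the Riesz theorem there is $\theta\in\HH_0$ with $2\pi(f\phi)=\langle\nabla\phi,\theta\rangle$ for all bounded $\phi$. By \eqref{ibp}, $f=-b_\theta$. So $D_k=\theta(\xi_{k-1},\xi_k)+f(\xi_{k-1})$ is a martingale difference, and $S_n-M_n=A_n(\nabla f-\theta)$. Since $\nabla f-\theta\in\HH_0$, Proposition \ref{propweak} applies.

Next, \eqref{KV} implies \eqref{Hm}, by the argument of Kipnis and Varadhan. Let $\nu$ be the spectral measure of $f$ for the self-adjoint operator $P$. Then
$$\frac1n\E(S_n^2)=\int_{[-1,1]}\frac1n\sum_{i,j=1}^nt^{|i-j|}\,\nu(dt).$$
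The integrand is nonnegative and tends to $(1+t)/(1-t)\in[0,\infty]$. By Fatou's lemma, $\int(1-t)^{-1}\nu(dt)<\infty$. Thus $f=(I-P)^{1/2}h$ with $h\in\LL^2(\pi)$, and \eqref{Hm} follows from \eqref{ibp}.

Finally, suppose that the chain is ergodic and that $(n^{-1/2}S_n)$ is tight. We prove \eqref{Hm} with the characteristic function resolvent of Brown \emph{et al.} (2026). For $0<p<1$, let $N_p$ be independent of the chain, with $\PP(N_p=n)=p(1-p)^{n-1}$ for $n\ge1$. Since $\E(pN_p)=1$, the family $(\sqrt p\,S_{N_p})_p$ is tight. So there is $t>0$ such that, with $u=t\sqrt p$, the functions
$$\gamma_p(x)=\E^x\exp\big(iu(f(\xi_0)+\dots+f(\xi_{N_p-1}))\big)$$
satisfy $|\pi(\gamma_p)|\ge1/2$ for all $p$. The Markov property gives $\gamma_p=e^{iuf}(p+(1-p)P\gamma_p)$, that is,
\begin{equation}\label{res}
(I-P)\gamma_p=(1-e^{-iuf})\gamma_p+p(1-P\gamma_p).
\end{equation}
Multiply by the conjugate of $\gamma_p$, integrate, and take real parts. Since $|\gamma_p|\le1$, we get
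$$\|\nabla\gamma_p\|^2\le u^2\big(\pi(f^2)+4t^{-2}\big).$$
Along some sequence $p\to0$, $\gamma_p$ converges weakly in $\LL^2(\pi)$. The limit is $P$-invariant by \eqref{res}, so it is a constant $\gamma$, and $|\gamma|\ge1/2$. For bounded $\phi$, \eqref{ibp} and \eqref{res} show that along this sequence
$$\frac{\langle\nabla\phi,\nabla\gamma_p\rangle}{2iu}=\pi\Big(\phi\,\frac{1-e^{-iuf}}{iu}\,\gamma_p\Big)+O(\sqrt p)\longrightarrow\gamma\,\pi(f\phi).$$
The left side is bounded by a constant times $\|\nabla\phi\|$, which proves \eqref{Hm}. $\square$

\subsection{Optimality of the bounded criterion}

\begin{prop}\label{sharp}
Let $a_n\ge0$ tend to infinity. There is a stationary ergodic sequence with $|X_0|=1$ such that $\|X_0\E_0(S_n)\|_1\le2+a_n$ for all $n$, and $(n^{-1/2}S_n)$ is not tight.
\end{prop}

\noindent\textbf{Proof.}
Choose an infinite set $J$ of positive integers so sparse that $\#\{j\in J:2^j\le n\}\le a_n$ for all $n$. Put $p_j=2^{-j}$ for $j\in J$, and $p_j=1$ otherwise. On $\{-1,1\}\times\{1,2,\dots\}$, let $\pi(\varepsilon,j)=2^{-j-1}$, and let $\mu$ be the probability proportional to $p_j\pi(\varepsilon,j)$. The kernel
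$$P((\varepsilon,j),\cdot)=(1-p_j)\delta_{(\varepsilon,j)}+p_j\mu$$
is irreducible, and it is reversible for $\pi$. For $f(\varepsilon,j)=\varepsilon$ we have $P^kf=(1-p_j)^kf$. Hence
$$\|X_0\E_0(S_n)\|_1\le\sum_{j\in J}\min(1,n2^{-j})\le a_n+2 .$$
The covariances $\E(X_0X_k)$, $k\ge1$, are nonnegative, with sum $\sum_{j\in J}(1-2^{-j})=\infty$. So \eqref{KV} fails, and Theorem \ref{thmB} rules out tightness. $\square$

\section{A maximal inequality for stopped reversible chains}\label{stopped}

We now prove Theorem \ref{thmstop}. For the stationary chain and a deterministic $\zeta$, such a bound follows from the forward and backward martingales of Lyons and Zheng (1988). Related crossing estimates, for functions of finite energy along transient chains, are due to Ancona, Lyons and Peres (1999). Under \eqref{occ} alone, time reversal is of no direct use.

Instead, we attach an element $I_m$ of $\HH$ to the part of the path where the running maximum of $|A_k(\theta)|$ has order $2^m$. We then show that the $I_m$ add up as if they were orthogonal. The telescoping weighted norm of Step 3 is inspired by the Bellman function proof of the Carleson embedding theorem; see Nazarov, Treil and Volberg (1999).

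We keep the notation of Section \ref{weak}, and we put $\bar\phi(x,y)=(\phi(x)+\phi(y))/2$. Then
\begin{equation}\label{leib}
\nabla(\phi\phi')=\bar\phi\,\nabla\phi'+\bar\phi'\,\nabla\phi .
\end{equation}
Dividing $\Lambda$ by $\kappa$, we may assume that $\kappa=1$. By \eqref{occ} and the Markov property,
\begin{equation}\label{edge}
\Lambda\Big(\sum_{s<\zeta}v(\xi_s,\xi_{s+1})^2\Big)\le\|v\|^2\quad\text{for }v\in\HH .
\end{equation}
In particular, the quantities below do not depend on the choice of versions.

\medskip\noindent\textit{Step 1. Levels.}
Write $A_k=A_k(\theta)$ and $A^*=\max_{k\le\zeta}|A_k|$. As $\zeta$ is bounded, \eqref{edge} shows that $\Lambda(A^{*2})<\infty$. For $m\in\mathbb Z$, put
$$\tau_m=\inf\{k:|A_k|>2^m\},\qquad\beta_m^2=4^m\Lambda(\tau_m\le\zeta),\qquad\beta^2=\sum_m\beta_m^2 .$$
The variable $G=\sum_m2^m\one_{\tau_m\le\zeta}$ satisfies $A^*\le G\le2A^*$ and $G^2=3\sum_m4^m\one_{\tau_m\le\zeta}$. Hence
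\begin{equation}\label{G}
\Lambda(A^{*2})\le\Lambda(G^2)=3\beta^2<\infty .
\end{equation}
The random sets $J_m=\{s:\tau_{m-1}\le s<\tau_m\wedge\zeta\}$ are disjoint, and $\{s\in J_m\}\in\mathcal G_s$. Let $\Phi_m=2^m\sgn(A_{\tau_m})\one_{\tau_m\le\zeta}$, so that $\Lambda(\Phi_m^2)=\beta_m^2$ and $\Lambda(|\Phi_m|)=2^{-m}\beta_m^2$.

By \eqref{occ} and the Radon--Nikodym theorem, there are functions $\rho_m\ge0$ and $q_m$ such that, for $\phi\in\LL^1(\pi)$,
$$\pi(\rho_m\phi)=\Lambda\Big(\sum_{s\in J_m}\phi(\xi_s)\Big),\qquad\pi(q_m\phi)=\Lambda\Big(\Phi_m\sum_{s\in J_m}\phi(\xi_s)\Big).$$
They satisfy $\sum_m\rho_m\le1$ and $|q_m|\le2^m\rho_m$. Put $\sigma_m=\sum_{i>m}\rho_i$. Finally, by \eqref{edge} and the Riesz theorem, there is $I_m\in\HH$ such that
$$\langle I_m,v\rangle=\Lambda\Big(\Phi_m\sum_{s\in J_m}v(\xi_s,\xi_{s+1})\Big)\quad\text{for }v\in\HH .$$

\medskip\noindent\textit{Step 2. Three estimates.}
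For bounded $\phi$ and for $v\in\HH$, we claim that
\begin{align}
|\langle I_m,\nabla\phi\rangle|&\le2^{1-m}\beta_m^2\,\|\phi\|_\infty,\label{e1}\\
\big|\langle I_m+\tfrac12\nabla q_m,v\rangle\big|&\le\beta_m\Big(\int\bar\rho_m\,v^2\,dQ\Big)^{1/2},\label{e2}\\
\|\nabla\sigma_m\|&\le\sqrt2\,2^{-m}\beta_m .\label{e3}
\end{align}
The bound \eqref{e1} holds because $J_m$ is an interval, so that the sum telescopes.

For \eqref{e2}, let $N=\sum_{s\in J_m}(v(\xi_s,\xi_{s+1})-b_v(\xi_s))$. By \eqref{ibp},
$$\langle I_m,v\rangle=\pi(q_mb_v)+\Lambda(\Phi_mN)=-\tfrac12\langle\nabla q_m,v\rangle+\Lambda(\Phi_mN).$$
Since $N$ is a sum of martingale differences, and since $v^2$ and $Q$ are symmetric,
$$\Lambda(N^2)\le\int\rho_m(x)\,v(x,y)^2\,Q(dx,dy)=\int\bar\rho_m\,v^2\,dQ .$$
The Cauchy--Schwarz inequality gives \eqref{e2}.

For \eqref{e3}, note that $\sigma_m$ is the occupation density of the times $\tau_m\le s<\zeta$. For $0\le\phi\le1$, the Markov property gives
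$$\pi(\sigma_m\,(I-P)\phi)=\Lambda\big(\one_{\tau_m<\zeta}\,(\phi(\xi_{\tau_m})-\phi(\xi_\zeta))\big)\le4^{-m}\beta_m^2 .$$
Take $\phi=\sigma_m$ and use \eqref{ibp}.

\medskip\noindent\textit{Step 3. Almost orthogonality.}
Fix a positive integer $R$. We show that
\begin{equation}\label{bessel}
\Big\|\sum_{|m|\le R}I_m\Big\|\le4\beta .
\end{equation}
Let $w_m=2-\sigma_m$, so that $1\le w_m\le2$ and $w_{m-1}=w_m-\rho_m$. For $|m|\le R$, put
$$V_m=I_m+\dots+I_R,\qquad U_m=\int\bar w_{m-1}V_m^2\,dQ,\qquad x_m^2=\int\bar\rho_mV_m^2\,dQ,$$
and set $V_{R+1}=0$ and $U_{R+1}=0$. As $V_m^2\le V_{m+1}^2+2I_mV_m$,
\begin{equation}\label{step}
U_m\le U_{m+1}+2\langle I_m,\bar w_mV_m\rangle-x_m^2 .
\end{equation}
Apply \eqref{e2} to $v=\bar w_mV_m\in\HH$, and then \eqref{leib}. This gives
\begin{align*}
2\langle I_m,\bar w_mV_m\rangle&\le4\beta_mx_m-\langle\bar w_m\nabla q_m,V_m\rangle\\
&=4\beta_mx_m-\langle\nabla(w_mq_m),V_m\rangle+\langle\bar q_m\nabla w_m,V_m\rangle .
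\end{align*}
Since $\|w_mq_m\|_\infty\le2^{m+1}$, the estimate \eqref{e1}, applied to each $I_i$ with $m\le i\le R$, yields
$$|\langle\nabla(w_mq_m),V_m\rangle|\le4\sum_{i\ge m}2^{m-i}\beta_i^2 .$$
Since $|\bar q_m|\le2^m\bar\rho_m\le2^m\bar\rho_m^{1/2}$, the estimate \eqref{e3} yields
$$|\langle\bar q_m\nabla w_m,V_m\rangle|\le2^m\|\nabla\sigma_m\|\,x_m\le\sqrt2\,\beta_mx_m .$$
Now $(4+\sqrt2)\beta_mx_m-x_m^2\le8\beta_m^2$, so \eqref{step} becomes
$$U_m\le U_{m+1}+8\beta_m^2+4\sum_{i\ge m}2^{m-i}\beta_i^2 .$$
Summing over $|m|\le R$, we obtain $\|V_{-R}\|^2\le U_{-R}\le16\beta^2$, which is \eqref{bessel}.

\medskip\noindent\textit{Step 4. Conclusion.}
Let $\Theta=\max_{s<\zeta}|\theta(\xi_s,\xi_{s+1})|$. By \eqref{edge}, $\Lambda(\Theta^2)\le\|\theta\|^2$. On $\{\tau_m\le\zeta\}$ we have $|A_{\tau_m}|>2^m$ and $|A_{\tau_{m-1}}|\le2^{m-1}+\Theta$. Hence
$$\langle I_m,\theta\rangle=\Lambda\big(\Phi_m(A_{\tau_m}-A_{\tau_{m-1}})\big)\ge\tfrac12\beta_m^2-\Lambda\big(\Theta\,2^m\one_{\tau_m\le\zeta}\big).$$
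Sum over $|m|\le R$, use \eqref{bessel}, and let $R\to\infty$. Together with \eqref{G}, this gives
$$\tfrac12\beta^2\le4\beta\|\theta\|+\Lambda(\Theta G)\le(4+\sqrt3)\,\beta\,\|\theta\| .$$
As $\beta$ is finite, we conclude that $\Lambda(A^{*2})\le3\beta^2\le12(4+\sqrt3)^2\|\theta\|^2\le400\,\|\theta\|^2$. $\square$

\end{document}
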